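\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem}
\newtheorem*{corA}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cu}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^n}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\numberwithin{equation}{section}

\begin{document}

\title[Centro-affine normal flows and lattice peeling]
{Centro-affine normal flows as scaling limits of lattice peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that convex hull peeling of the lattice points in a convex body of $\R^{n+1}$ converges to the affine normal flow as the mesh tends to zero. In the plane, this is a conjecture of Eppstein, Har-Peled and Nivasch. It follows that the number of convex layers of $\{1,\dots,N\}^d$ is asymptotic to a constant multiple of $N^{2d/(d+1)}$ in every dimension. More generally, for every $p\geq1$, we obtain the $p$-centro-affine normal flow as the scaling limit of an erosion of lattice polytopes.
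\end{abstract}

\maketitle

\section{Introduction}
Let $K\subset\R^{n+1}$, $n\geq1$, be a convex body with the origin in its interior, and let
$$s_K(z):=\max_{X\in K}\langle X,z\rangle,\qquad z\in\Sp,$$
be its support function. If $\partial K$ is smooth and positively curved, we regard its Gauss curvature $\cu$ as a function on $\Sp$. We write $V$ for volume, $d_H$ for the Hausdorff distance, and $B_r$ for the closed ball of radius $r$ about the origin.

Fix a real number $p\geq1$. The $p$-centro-affine normal flow, or $p$-flow, is the evolution
\begin{equation}\label{e: flow}
\partial_ts=-s\left(\frac{\cu}{s^{n+2}}\right)^{\frac{p}{n+1+p}}.
\end{equation}
It was introduced by Stancu \cite{S}, who proved short time existence. For $p=1$ it is the affine normal flow $\partial_ts=-\cu^{1/(n+2)}$. In that case, by a theorem of B.~Andrews \cite{BA}, every convex body is the initial value of a solution which is smooth and positively curved for $t>0$ and shrinks to a point with ellipsoidal limiting shape. For smooth, positively curved, origin-symmetric data, Ivaki and Stancu \cite{IS} proved that if $p<\frac{n+1}{n-1}$, then the solution exists until its volume vanishes and, after normalization, converges sequentially to a ball modulo $SL(n+1)$. The planar case is due to Ivaki \cite{I}.

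We will show that these flows describe the large scale behavior of a simple process on lattice polytopes. Let $P$ be a polytope with the origin in its interior, and let $N_P(X)$ be its normal cone at a vertex $X$. The centro-affine curvature carried by $X$ is
$$m_P(X):=\int_{N_P(X)\cap\Sp}s_P^{-(n+1)}\,dz=(n+1)\,V\big(\{\xi\in N_P(X):\langle\xi,X\rangle\leq1\}\big).$$
A \emph{grid} $\Gamma$ is a translate of a full rank lattice, and $\det\Gamma$ is the covolume of that lattice. Give mass $w_0=1$ to the points of $\Gamma\cap K$ and mass $0$ to the other points of $\Gamma$. Put $P_t:=\conv\{w_t>0\}$, and let each vertex $X$ of $P_t$ lose mass according to
\begin{equation}\label{e: erosion}
\partial_t^+w_t(X)=-(\det\Gamma)^{-\frac{p+1}{n+1+p}}\;m_{P_t}(X)^{\frac{p-1}{n+1+p}},
\end{equation}
while all other masses stay constant. The masses are continuous and piecewise linear in $t$, and $P_t$ changes whenever a vertex is used up. We call $\{P_t\}$ the \emph{$p$-erosion} of $K$ on $\Gamma$. If $p>1$, we stop it when the origin leaves the interior of $P_t$.

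If $p=1$, the last factor in (\ref{e: erosion}) is read as $1$ and the origin plays no role. All vertices are then deleted together, once in every time interval of length $(\det\Gamma)^{2/(n+2)}$. This is \emph{convex hull peeling}. The number of steps needed to delete all points is the \emph{layer number} of $\Gamma\cap K$.

Har-Peled and Lidick\'y \cite{HL} showed that the layer number of $\{1,\dots,N\}^2$ has order $N^{4/3}$. On experimental evidence, Eppstein, Har-Peled and Nivasch \cite{EHN} conjectured that peeling a planar convex region on finer and finer square grids converges to the affine normal flow. Rote, R\"uber and Saghafian \cite{RRS} confirmed this for parabolas with a vertical axis, using explicit periodic polygons. In dimension $d\geq3$, Ambrus, Hsu, Peng and Yan \cite{AHPY} bounded the layer number of $\{1,\dots,N\}^d$ from below by a multiple of $N^{2d/(d+1)}$. The best upper bound known to us has order $N^2$, see Dillon and Varadarajan \cite{DV}. For \emph{random} points, Calder and Smart \cite{CS} proved convergence of peeling to the affine normal flow in all dimensions. Their martingale argument relies on independence, which a lattice does not have.

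Our result is the following.

\begin{thmA}[Main Theorem]
For every $n\geq1$ and $1\leq p<\infty$ there is a constant $c=c(n,p)\in(0,\infty)$ with the following property. Let $\{K_t\}_{[0,T)}$ be a continuous family of convex bodies with the origin in their interiors, which for $t>0$ is a smooth, positively curved solution of (\ref{e: flow}). Let $L$ be any lattice of covolume one, and let $\{P^\e_t\}$ be the $p$-erosion of $K_0$ on any translate of $\e L$. Then, for every $t_1<T/c$, the erosion is defined on $[0,t_1]$ when $\e$ is small, and
$$\lim_{\e\to0}\ \sup_{0\leq t\leq t_1}d_H(P_t^\e,K_{ct})=0.$$
\end{thmA}

\begin{corA}[Lattice peeling]
Let $K\subset\R^{n+1}$ be an arbitrary convex body, let $\{K_t\}_{[0,T)}$ be its maximal affine normal flow, let $L$ be a lattice of covolume one, and put $c=c(n,1)$.
\begin{enumerate}
\item For $t<T/c$, the convex hull of what remains of $K\cap\e L$ after $\lfloor t\,\e^{-\frac{2(n+1)}{n+2}}\rfloor$ peeling steps converges to $K_{ct}$ as $\e\to0$.
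\item The layer number of $K\cap\e L$ is $(T/c+o(1))\,\e^{-\frac{2(n+1)}{n+2}}$.
\end{enumerate}
In particular, for each $d\geq2$ the layer number of $\{1,\dots,N\}^d$ is asymptotic to a positive constant times $N^{2d/(d+1)}$.
\end{corA}

Together with \cite{BA}, this shows that the deep layers of every convex body become ellipsoidal, as first $\e\to0$ and then $t\to T/c$. By \cite{IS}, the same holds along a sequence of times for the $p$-erosion, for the data and exponents treated there. At the end of the paper we deduce from \cite{RRS} that $c(1,1)=(2\zeta(3)/\pi^2)^{1/3}$. We do not determine the other constants, and we obtain no rate of convergence.

The proof compares erosions with smooth test surfaces, as is usual for monotone schemes \cite{BS}. The difficulty is that the speed of a lattice polytope depends on the arithmetic of its normal direction. We show that, as a test surface slides, the normals at the contact points are spread over a set whose measure is bounded below. By equidistribution and ergodicity, almost every lattice then occurs as a blow-up at contact points. Hence a contact from inside and a contact from outside, coming from two unrelated sequences of erosions, can be blown up on \emph{the same} lattice, where they can be compared. The use of the measure of a contact set together with ergodicity comes from stochastic homogenization \cite{CSW}. The anisotropic rescaling of a lattice around a direction is familiar from the work of Marklof and Str\"ombergsson on the Lorentz gas \cite{MS}.

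\section{Uniform upper and lower bounds on the speed}
Throughout the paper, $L$ has covolume one and
$$\beta:=\frac{p}{n+1+p},\qquad\gamma:=\frac{p-1}{n+1+p}\in[0,1),\qquad\delta:=\e^{\frac{n+1}{n+2}}.$$
A translate of $\e L$ has covolume $\delta^{n+2}$, and on it a vertex loses mass at the rate
\begin{equation}\label{e: rate}
\delta^{-2}\big(\delta^{-n}m_{P_t}(X)\big)^\gamma.
\end{equation}
Zeroth powers are always equal to $1$. For subsets of $\R^n$ and $\Sp$, we denote the $n$-dimensional outer measure by $|\cdot|$.

We record two elementary facts. First, a vertex stays a vertex until it is deleted. So every grid point of $P_t$ which is not a vertex has mass $1$. Second, a map $A\in GL(n+1)$ multiplies $\det\Gamma$ by $|\det A|$, $m_P$ by $|\det A|^{-1}$, and $\cu/s^{n+2}$ by $|\det A|^{-2}$. Therefore the transformation
\begin{equation}\label{e: symmetry}
\{K_t\}\longmapsto\{AK_{|\det A|^{-2\beta}t}\}
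\end{equation}
maps erosions on $\Gamma$ to erosions on $A\Gamma$, and solutions of (\ref{e: flow}) to solutions.

We will use the following theorem of G.~E.~Andrews several times.

\begin{thmA}[Number of vertices]\cite{GA}
A polytope $P\subset\R^{n+1}$ with non-empty interior and vertices in a grid $\Gamma$ has at most $C_n(V(P)/\det\Gamma)^{\frac n{n+2}}$ vertices.
\end{thmA}

\begin{lemma}[Upper bound on the speed]\label{lem: upper}
Suppose that $B_\varrho\subset\inte K$. Let $\{P_t\}$ be the erosion of $K$ on a translate of $\e L$, with $\e$ small, and let $t_\e$ be the first time at which $B_\varrho\not\subset P_t$. Then
$$d_H(P_t,P_{t'})\leq C(t'-t+\e)^{\frac1{n+1}}\qquad\text{for }0\leq t<t'\leq t_\e,$$
where $C$ depends only on $n,p,K,L$ and $\varrho$.
\end{lemma}
\begin{proof}
For $t<t_\e$, the polytope $P_t$ has $N\leq C\delta^{-n}$ vertices, and $\sum_Xm_{P_t}(X)\leq C$. By H\"older's inequality, $\delta^{n+2}\sum_Xw_t(X)$ decreases at a rate of at most
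$$\delta^{n(1-\gamma)}N^{1-\gamma}\Big(\sum_Xm_{P_t}(X)\Big)^\gamma\leq C.$$
Interior grid points have mass $1$, so $\delta^{n+2}\sum_Xw_t(X)=V(P_t)+O(\e)$ for all $t\leq t_\e$. Thus $V(P_t)-V(P_{t'})\leq C(t'-t+\e)$. In particular, $P_{t_\e}$ is not empty.

Suppose that $s_{P_t}(z)-s_{P_{t'}}(z)=h$. Contract $B_\varrho$, with ratio $h/\operatorname{diam}K$, towards a vertex of $P_t$ with normal $z$. The interior of the resulting ball lies in $P_t\setminus P_{t'}$. Hence $h^{n+1}\leq C(V(P_t)-V(P_{t'}))$.
\end{proof}

\begin{lemma}[Lower bound on the speed]\label{lem: lower}
There are $c_0,C>0$, depending only on $n,p$ and $L$, such that every erosion on a translate of $\e L$ satisfies
$$\int_{\Sp}s_{P_{t'}}\,dz\leq\int_{\Sp}s_{P_t}\,dz-c_0(t'-t)+C\delta^2,$$
provided it is defined on $[t,t']$, $P_t\subset B_1$ and $P_{t'}\neq\emptyset$.
\end{lemma}
\begin{proof}
Let $P\subset B_1$ be one of the polytopes occurring during $[t,t')$. For $Y\in\partial B_3$, take a vertex $X$ farthest from $Y$, and put $z=(X-Y)/|X-Y|$. Since $|X-Y|\leq4$,
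\begin{equation}\label{e: ball}
\langle z,v\rangle\leq-|v|^2/8\qquad\text{whenever }X+v\in P.
\end{equation}
In particular, $z$ determines $X=X(z)$. For fixed $X\in B_1$, the map $Y\mapsto z$ is bi-Lipschitz with an absolute constant. So the set $G$ of directions obtained in this way has measure at least $3\kappa$, where $\kappa=\kappa(n)>0$.

Let $h=\theta\delta^2$. The directions $z$ for which some non-zero $v\in\e L$ satisfies $|v|^2\leq8h$ and $|\langle z,v\rangle|\leq h$ form a set of measure at most
$$C\sum_{v\in\e L,\ 0<|v|^2\leq8h}\frac h{|v|}\leq C\,\frac h\e\Big(\frac{\sqrt h}\e\Big)^n=C\theta^{\frac{n+2}2}.$$
Fix $\theta>0$ so that this is at most $\kappa$, and remove these directions from $G$. By (\ref{e: ball}), for each remaining $z$, every grid point $X'\neq X(z)$ of $P$ satisfies
\begin{equation}\label{e: gap}
\langle z,X'\rangle<\langle z,X(z)\rangle-h.
\end{equation}
If $p>1$, then $P$ has interior points, and so it has $N\leq C\delta^{-n}$ vertices. In that case, we also remove all normal cones of spherical measure less than $\kappa/N$. A set $G'$ with $|G'|\geq\kappa$ is left. As $m_P(X)\geq|N_P(X)\cap\Sp|$, the vertex $X(z)$ loses mass at a rate of at least $\delta^{-2}/C$ for each $z\in G'$. For $p=1$ this rate is $\delta^{-2}$.

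Consider the function
$$\tilde s_t(z):=\max\{\langle z,X\rangle+hw_t(X):w_t(X)>0\}.$$
It is non-increasing in $t$, and $s_{P_t}\leq\tilde s_t\leq s_{P_t}+h$. While the polytope equals $P$ and $z\in G'$, the maximum is attained at $X(z)$, by (\ref{e: gap}). It then decreases at a rate of at least $\theta/C$. Integration over the sphere and over time proves the lemma.
\end{proof}

\section{The lattice seen from a tangent plane}
Write vectors as $(x,y)\in\R^n\times\R$. Let $\mathcal X$ be the space of lattices of covolume one, with its $SL(n+1)$ invariant probability measure $\nu$. For a slope $q\in\R^n$, put
$$u(q)(x,y):=(x,y-q\cdot x),\qquad D_\e(x,y):=\Big(\frac\e\delta x,\frac\e{\delta^2}y\Big),$$
$$L_\e(q):=D_\e u(q)L\in\mathcal X.$$
Thus $L_\e(q)$ is the lattice $\e L$ in coordinates adapted to a cap of slope $q$, width $\delta$ and height $\delta^2$. We have $D_\e u(q)D_\e^{-1}=u(q/\delta)$, so $U:=\{u(q):q\in\R^n\}$ is the horospherical group expanded by $D_\e$ as $\e\to0$. We recall three classical results.

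\begin{thmA}[Equidistribution]\cite{KM}, see also \cite{MS}.
For every $L\in\mathcal X$ and every ball in $\R^n$, the image of normalized Lebesgue measure on the ball under $q\mapsto L_\e(q)$ converges weakly to $\nu$ as $\e\to0$.
\end{thmA}

\begin{thmA}[Moore's ergodicity theorem]\cite{M}
Every $U$-invariant Borel subset of $\mathcal X$ has measure $0$ or $1$.
\end{thmA}

\begin{thmA}[Flatness theorem]\cite{KL}
If a convex body in $\R^{n+1}$ contains no point of a lattice, then some non-zero vector of the dual lattice, viewed as a linear function, has oscillation at most $C_n$ on the body.
\end{thmA}

We denote by $Q^{[r]}$ the open $r$-neighborhood of a set $Q\subset\R^n$.

\begin{lemma}[Almost every lattice is a limit]\label{lem: select}
Let $\e_j\to0$, and let $Q_j$ be subsets of the unit ball of $\R^n$ such that $\liminf_j|Q_j^{[\rho\delta_j]}|>0$ for some fixed $\rho>0$. Then, for almost every $\Lambda\in\mathcal X$, there are $q_j\in Q_j$ such that a subsequence of $L_{\e_j}(q_j)$ converges to a point of $U\Lambda$.
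\end{lemma}
\begin{proof}
Let $\nu_j$ be the image of Lebesgue measure on $Q_j^{[\rho\delta_j]}$ under $q\mapsto L_{\e_j}(q)$. By equidistribution, the $\nu_j$ are dominated by measures converging weakly to a multiple of $\nu$. Hence a subsequence converges weakly to a non-zero measure $\nu_\infty\leq C\nu$. The support $\mathcal S$ of $\nu_\infty$ has $\nu(\mathcal S)>0$. By ergodicity, the $\sigma$-compact set $U\mathcal S$ has full measure.

Let $\Lambda\in U\Lambda'$ with $\Lambda'\in\mathcal S$. Along a subsequence, there are $q_j'\in Q_j^{[\rho\delta_j]}$ with $L_{\e_j}(q_j')\to\Lambda'$. Choose $q_j\in Q_j$ with $|q_j-q_j'|<\rho\delta_j$. Then
$$L_{\e_j}(q_j)=u\big((q_j-q_j')/\delta_j\big)L_{\e_j}(q_j'),$$
and a further subsequence converges to a point of $U\Lambda'=U\Lambda$.
\end{proof}

Let $W_\rho:=\{|x|\leq\rho/8,\ |y|\leq\rho^2/8\}$. Given $\e$, we call a slope $q$ \emph{$\rho$-regular} if every translate of $W_\rho$ meets $L_\e(q)$. This property persists when $\rho$ increases, and each slope has it for large $\rho$.

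\begin{lemma}[Irregular slopes]\label{lem: irregular}
Let $I_\rho$ be the set of slopes $|q|\leq1$ which are not $\rho$-regular. There is $C=C(n,L)$ such that, for all small $\e$ and all $\rho\geq1$,
$$\big|I_\rho^{[2\rho\delta]}\big|\leq C\rho^{-(n+2)}.$$
\end{lemma}
\begin{proof}
The dual lattice of $L_\e(q)$ consists of the vectors $\e^{-1}(\delta(\xi+\eta q),\delta^2\eta)$, with $(\xi,\eta)$ in the dual lattice $L^*$. If $q\in I_\rho$, the flatness theorem gives a non-zero $(\xi,\eta)\in L^*$ such that
$$|\xi+\eta q|\leq\frac{C\e}{\rho\delta},\qquad|\eta|\leq\frac{C\e}{(\rho\delta)^2}.$$
Since $\e/\delta\to0$ and $L^*$ is discrete, $|\xi|\leq2|\eta|$ for small $\e$. The first inequality remains true, with $3C$ in place of $C$, when $q$ is moved by at most $2\rho\delta$. For fixed $(\xi,\eta)$, it confines the slope to a ball of radius $3C\e/(\rho\delta|\eta|)$. Finally, the sum of $|v|^{-n}$ over $v\in L^*$ with $0<|v|\leq Y$ is at most $CY$. The measure in question is therefore at most
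$$C\Big(\frac\e{\rho\delta}\Big)^n\frac\e{(\rho\delta)^2}=C\rho^{-(n+2)}.\qedhere$$
\end{proof}

\section{Inner and outer speeds}
By (\ref{e: symmetry}), it will suffice to study contact at the south pole of the unit sphere. We give the point $X\in\R^{n+1}$ the coordinates $(x,y)$ defined by $X=(x,y-1)$. So the south pole is $(0,0)$, and the origin is $o=(0,1)$.

Consider erosions $\{P^j_t\}$ on translates $\Gamma_j$ of $\e_jL$, where $\e_j\to0$. They may start from any convex bodies at any times. Suppose that, on a fixed time interval about $0$, they are all defined and contain a fixed ball about $o$. Let
$$f^j_t(x):=\min\{y:(x,y)\in P^j_t\}.$$
These functions are convex in $x$. In $t$ they are non-decreasing, piecewise constant and right-continuous. Suppose that they converge uniformly near $(x,t)=(0,0)$ to a continuous function $f$ with $f_0(0)=0$. We call such an $f$ a \emph{limit graph}.

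A number $a_0$ is an \emph{inner speed} if some limit graph satisfies, near $(0,0)$,
\begin{equation}\label{e: inner}
f_t(x)\leq\tfrac12\lambda_0|x|^2+a_0t+Mt^2\qquad\text{for some }\lambda_0<1,\ M>0.
\end{equation}
A number $b_0$ is an \emph{outer speed} if some limit graph satisfies, near $(0,0)$,
\begin{equation}\label{e: outer}
f_t(x)\geq\tfrac12\lambda_0|x|^2+b_0t-Mt^2\qquad\text{for some }\lambda_0>1,\ M>0.
\end{equation}
All lattices $L$ and all sequences are allowed here, so these two sets of numbers depend only on $n$ and $p$. This section is devoted to the following theorem.

\begin{theorem}\label{thm: speeds}
The number $c:=\sup(\{0\}\cup\{\text{inner speeds}\})$ is finite, and every outer speed $b_0$ satisfies $\max\{b_0,0\}\geq c$.
\end{theorem}

We first describe the blow-up. For a vertex $X$ of a polytope $P$, put
$$\mu^R_P(X):=\big|\{q\in\R^n:|q|\leq R,\ (q,-1)\in N_P(X)\}\big|,\qquad\mu_P:=\mu_P^\infty.$$
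Let $\Phi$ be an affine map of determinant $\delta^{-(n+2)}$. Consider the normals $(q,-1)$ of $\Phi P$ at $\Phi X$ with $q$ in a given Borel set $Q$. By the expression of $m_P$ as a volume, their contribution to $m_P(X)$ is
\begin{equation}\label{e: m}
\delta^{-(n+2)}\int_Q\langle(q,-1),\Phi X-\Phi o\rangle^{-(n+1)}\,dq.
\end{equation}
To a point $(x_j,y_j)$ and a slope $q_j$ we associate the map
\begin{equation}\label{e: Phi}
\Phi_j(x,y):=\left(\frac{x-x_j}{\delta_j},\ \frac{y-y_j-q_j\cdot(x-x_j)}{\delta_j^2}\right).
\end{equation}
It takes $\Gamma_j$ to a translate of $L_{\e_j}(q_j)$. In the rescaled space, $B_R$ is centered at $(0,0)$.

\begin{lemma}[Blow-up]\label{lem: blow}
Suppose that $x_j$ is bounded, that $1-y_j+q_j\cdot x_j\to\sigma>0$, and that $L_{\e_j}(q_j)$ converges to a point of $U\Lambda$. Along a subsequence, there are volume preserving affine maps $A_j$ with the following properties.
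\begin{enumerate}
\item The map $\Psi_j:=A_j\Phi_j$ takes $\Gamma_j$ onto $\Lambda$. If $(x_j,y_j)\in\Gamma_j$, then $A_j$ is linear.
\item The $A_j$ converge to the composition of a translation and an element of $U$.
\item Fix $R,R'>0$. Let $P$ be a polytope with $o\in\inte P$, and let $X$ be a vertex with $\Psi_jX\in B_R$. Then the normals $(q,-1)$ of $\Psi_jP$ at $\Psi_jX$ with $|q|\leq R'$ contribute
$$\big(\sigma^{-(n+1)}+o(1)\big)\,\delta_j^n\,\mu^{R'}_{\Psi_jP}(\Psi_jX)$$
to $m_P(X)$, uniformly in $P$ and $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
We can write $\Phi_j\Gamma_j=g_j\Lambda+v_j$, where $g_j\in SL(n+1)$ converges to an element of $U$ and $v_j$ is bounded. We take $v_j=0$ if $(x_j,y_j)\in\Gamma_j$. Pass to a subsequence along which $v_j$ converges, and put $A_j=g_j^{-1}(\,\cdot-v_j)$. This gives (1) and (2).

We have $\delta_j^2\Phi_jo\to(0,\sigma)$, and $U$ fixes vertical vectors, so $\delta_j^2\Psi_jo\to(0,\sigma)$ as well. For $\Phi=\Psi_j$, the inner product in (\ref{e: m}) is thus $\delta_j^{-2}(\sigma+o(1))$. This gives (3).
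\end{proof}

By a \emph{process on $\Lambda$} we mean a family of masses $w_\tau$ on $\Lambda$ obtained from an erosion by an affine change of space and an increasing affine change of time. Its polytopes are $P_\tau=\conv\{w_\tau>0\}$, and its \emph{rate} at $X$ is $-\partial^+_\tau w_\tau(X)$.

We say that $\Lambda$ carries an \emph{inner model of speed $a>0$} if there is $C>0$ such that, for every $R>0$, some process on $\Lambda$ satisfies, for $\tau\in[-R,0]$:
\begin{itemize}
\item[(I1)] $P_\tau\supset\Pi_\tau\cap B_R$, where $\Pi_\tau:=\{y\geq\frac12|x|^2+a\tau+C(1+|x|)\}$;
\item[(I2)] $P_0\cap B_R\subset\{y\geq C^{-1}|x|^2-C\}$;
\item[(I3)] the rate at each vertex $X\in B_R$ is at most $\mu_{P_\tau}(X)^\gamma$.
\end{itemize}
We say that $\Lambda$ carries an \emph{outer model of speed $b>0$} if there are $C>0$ and $\lambda>1$ such that, for every $R>0$, some process on $\Lambda$, with polytopes $P'_\tau$, satisfies, for $\tau\in[-R,0)$:
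\begin{itemize}
\item[(O1)] $P'_\tau\cap B_R\subset\Pi'_\tau:=\{y\geq\frac12\lambda|x|^2+b\tau-C(1+|x|)\}$;
\item[(O2)] $(0,0)\in P'_\tau$;
\item[(O3)] the rate at each vertex $X\in B_R$ is at least $\mu^R_{P'_\tau}(X)^\gamma$.
\end{itemize}

\begin{lemma}[Contact from outside]\label{lem: outer}
If $b_0$ is an outer speed and $b>\max\{b_0,0\}$, then almost every $\Lambda\in\mathcal X$ carries an outer model of speed $b$.
\end{lemma}
\begin{proof}
Let $f^j\to f$ be as in (\ref{e: outer}). Fix $\lambda\in(1,\lambda_0)$ and $\theta>0$ with $(1+\theta)b_0<b$, and put $\psi(t)=b_0t-(M+1)t^2$. We work on a box $|x|,|t|\leq r$ which is so small that $(1+\theta)\psi'\leq b$ on it.

For $\zeta\in\R^n$, minimize over the box the lower semicontinuous function
$$f^j_{t-}(x)-\tfrac12\lambda|x|^2-\zeta\cdot x-\psi(t),$$
where $t-$ denotes the limit from the left. This function is $o(1)$ at $(0,0)$, and it is at least $\frac12(\lambda_0-\lambda)|x|^2+t^2-\zeta\cdot x-o(1)$ everywhere. So there is $r_1\in(0,r)$ such that, for $|\zeta|\leq r_1$ and large $j$, all minimizers satisfy $|x|,|t|\leq r/2$. Choose one, $(x(\zeta),t(\zeta))$. A strictly convex graph touches $P^j_{t(\zeta)-}$ from below over $x(\zeta)$. The point of contact is therefore a vertex, and belongs to $\Gamma_j$. The slope of the graph at this point is $q(\zeta)=\lambda x(\zeta)+\zeta$.

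Adding the minimality inequalities for $\zeta$ and $\zeta'$, we get
$$(\zeta-\zeta')\cdot(x(\zeta)-x(\zeta'))\geq0.$$
Hence $|q(\zeta)-q(\zeta')|\geq|\zeta-\zeta'|$. The set $Q_j$ of contact slopes thus has outer measure at least that of a ball of radius $r_1$.

By Lemma \ref{lem: select}, for almost every $\Lambda$ there is a subsequence of contact points $(x_j,y_j)$, with times $t_j$ and slopes $q_j$, to which Lemma \ref{lem: blow} applies. If $r$ was chosen small enough, then $|q_j|\leq1$, $\sigma>0$ and $\sigma^{n+1}<1+\theta$. Define $\tau$ by $t=t_j+(1+\theta)\delta_j^2\tau$. For $\tau<0$, the polytope $\Phi_jP^j_t$ contains $(0,0)$. On bounded sets of $(x,\tau)$ with $\tau<0$, it lies above $\frac12\lambda|x|^2+b\tau$ when $j$ is large.

Parts (1) and (2) of Lemma \ref{lem: blow} now give (O1) and (O2) for $\Psi_jP^j_t$, for any fixed $R$ and large $j$. The constant $C$ depends only on $\lim A_j$. By part (3) and (\ref{e: rate}), the rate at a vertex in $B_R$ is at least $(1+\theta)(\sigma^{-(n+1)}+o(1))^\gamma(\mu^R)^\gamma$, which gives (O3).
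\end{proof}

Contact from inside is harder. A sliding paraboloid could keep touching the same few facets, and the contact slopes would then not spread out. We exclude this by showing that a polytope which moves at a positive speed must be curved at the contact point.

\begin{lemma}[Contact from inside]\label{lem: inner}
If $a_0$ is an inner speed and $0<a<a_0$, then $a\leq C_n$, and almost every $\Lambda\in\mathcal X$ carries an inner model of speed $a$.
\end{lemma}
\begin{proof}
Let $f^j\to f$ be as in (\ref{e: inner}). Fix $\theta\in(0,1)$ with $(1-\theta)a_0>a$, and put $\psi(t)=a_0t+(M+1)t^2$. Choose $r<1/4$ so small that, for $|x|,|t|\leq r$ and large $j$, we have $(1-\theta)\psi'\geq a$, $|f^j|\leq1/4$ and $(x,1)\in\inte P^j_t$.

\smallskip
\noindent\textbf{a.} \emph{The contact points.} For $\zeta\in\R^n$, let
$$e(\zeta):=\max_{|x|,|t|\leq r}\Big(f^j_t(x)-\tfrac12|x-\zeta|^2-\psi(t)\Big).$$
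The maximum exists by upper semicontinuity. Put $r_2:=\min\{r/2,\sqrt{ar}/2\}$. As in the previous proof, there is $r_1\in(0,r_2/2)$ such that, for $|\zeta|\leq r_1$ and large $j$, all maximizers satisfy $|x|,|t|\leq r/2$. Choose one, $(x(\zeta),t(\zeta))$. The convex function $f^j_{t(\zeta)}$ is touched from above at $x(\zeta)$, so it is differentiable there, with gradient $q(\zeta)=x(\zeta)-\zeta$.

Rescale by (\ref{e: Phi}) at this point of the graph, with this slope, and set $t=t(\zeta)+(1-\theta)\delta^2\tau$, where $\delta=\delta_j$. The rescaled graphs $F_\tau$ satisfy
\begin{equation}\label{e: F}
F_0\geq0,\qquad F_\tau(x)\leq\tfrac12|x|^2+a\tau\quad\text{for }|x|\leq\frac r{2\delta},\ \ -\frac r{2\delta^2}\leq\tau\leq0.
\end{equation}
A vertex on this part of the graph has interior points directly above it, so all its normals are multiples of vectors $(q,-1)$. Since $(0,1/2)\in P_t^j$, the inner product in (\ref{e: m}) is at least $\delta^{-2}/2$. The rate at such a vertex, in the time $\tau$, is therefore at most $2^{n+1}\mu^\gamma$.

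\smallskip
\noindent\textbf{b.} \emph{A lower bound on the curvature.} Suppose that $q(\zeta)$ is $\rho$-regular, and let $v\in\R^n$ satisfy
$$|v|=\ell\rho\leq r_2/\delta,\qquad\ell\geq1,\qquad F_0(v)\leq\rho^2.$$
We claim that
\begin{equation}\label{e: claim}
a\,\ell^{\frac2{n+2}}\leq C_n.
\end{equation}
Let $\tau_0=-2\rho^2/a$, which lies in the time interval of (\ref{e: F}). Then $F_{\tau_0}(x)\leq-\rho^2$ for $|x|\leq\rho$, and $F_{\tau_0}(v)\leq\rho^2$. Let $J$ be the segment from $0$ to $v/4$. Every point of $J^{[\rho/2]}$ has the form $\alpha v+(1-\alpha)x$ with $0\leq\alpha\leq1/4$ and $|x|\leq\rho$. By convexity,
\begin{equation}\label{e: tube}
F_{\tau_0}\leq-\rho^2/2\quad\text{and}\quad F_0\leq\rho^2\qquad\text{on }J^{[\rho/2]}.
\end{equation}
Consider the open convex set
$$E:=J^{[\rho/4]}\times(-\rho^2/2,0).$$
Its grid points have mass $1$ at time $\tau_0$, and mass $0$ at time $0$. We will compare their number with the rate at which they can be eroded.

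By regularity, $W_\rho$ contains a measurable fundamental domain of the rescaled lattice, of volume one. Its translates by the grid points of $E$ cover $J^{[\rho/8]}\times(-3\rho^2/8,-\rho^2/8)$. Hence $E$ contains at least $\ell\rho^{n+2}/C_n$ grid points.

Now fix $\tau\in[\tau_0,0]$, and let $N$ be the number of vertices in $E$ at that time. The grid points of a translate of $3W_\rho$ do not lie in a hyperplane, because any hyperplane misses some translate of $W_\rho$ contained in it. So we can add grid points of $E+3W_\rho$ to these $N$ vertices, each outside the affine hull of the preceding points, until the convex hull has interior points. No vertex is lost in doing so. The theorem on the number of vertices gives
$$N\leq C_nV(E+3W_\rho)^{\frac n{n+2}}\leq C_n\ell^{\frac n{n+2}}\rho^n.$$
By (\ref{e: tube}) and $F_\tau\leq F_0$, each normal $(q,-1)$ at one of these vertices has $|q|\leq6\rho$. Distinct normal cones have disjoint interiors, so the sum of $\mu$ over these vertices is at most $C_n\rho^n$. By H\"older's inequality, the total rate in $E$ is at most
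$$C_nN^{1-\gamma}\rho^{n\gamma}\leq C_n\ell^{\frac n{n+2}}\rho^n.$$
It follows that $\ell\rho^{n+2}\leq C_n|\tau_0|\,\ell^{\frac n{n+2}}\rho^n$, which is (\ref{e: claim}).

For large $j$, every slope $|q|\leq1$ is $(r_2/\delta)$-regular, because the covering radius of $\e_jL$ tends to zero. Taking $\rho=r_2/\delta$ and $\ell=1$, we obtain $a\leq C_n$.

Next, fix $\ell\geq1$ for which (\ref{e: claim}) fails. Applying the claim with $|v|/\ell$ in place of $\rho$, we find that, if $q(\zeta)$ is $\rho$-regular, then
\begin{equation}\label{e: curved}
F_0(v)\geq\ell^{-2}|v|^2\qquad\text{for }\ell\rho\leq|v|\leq r_2/\delta.
\end{equation}

\smallskip
\noindent\textbf{c.} \emph{The contact slopes spread out.} Let $|\zeta|,|\zeta'|\leq r_1$. Use $(x(\zeta)+\zeta'-\zeta,t(\zeta))$ as a competitor in the definition of $e(\zeta')$. This gives
$$e(\zeta')\geq e(\zeta)+q(\zeta)\cdot(\zeta'-\zeta)+\delta^2F_0\big((\zeta'-\zeta)/\delta\big).$$
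In the same way, $e(\zeta)\geq e(\zeta')+q(\zeta')\cdot(\zeta-\zeta')$. Adding these inequalities and using (\ref{e: curved}), we obtain
\begin{equation}\label{e: spread}
|\zeta-\zeta'|\leq\ell^2\max\{\rho\delta,\,|q(\zeta)-q(\zeta')|\}\qquad\text{if $q(\zeta)$ is $\rho$-regular.}
\end{equation}
Let $Z$ be any set of parameters whose slopes are $\rho$-regular. Take a maximal $\rho\delta$-separated subset $\{q(\zeta_i)\}$ of $q(Z)$. By (\ref{e: spread}), the balls of radius $\ell^2\rho\delta$ about the $\zeta_i$ cover $Z$. Consequently,
\begin{equation}\label{e: measure}
|Z|\leq(2\ell^2)^n\,\big|q(Z)^{[\rho\delta]}\big|.
\end{equation}
By (\ref{e: measure}) and Lemma \ref{lem: irregular}, the parameters whose slopes are $2^k$-regular but not $2^{k-1}$-regular, $k\geq1$, form a set of outer measure at most $C2^{-k(n+2)}$. Here $C$ is independent of $j$ and $k$. Summing over $k$, we find $\rho_0$, independent of $j$, such that the parameters with $\rho_0$-regular slopes make up at least half of the ball $|\zeta|\leq r_1$ in outer measure. Let $Q_j$ be the set of their slopes. By (\ref{e: measure}) again, $\liminf_j|Q_j^{[\rho_0\delta_j]}|>0$.

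\smallskip
\noindent\textbf{d.} \emph{The blow-up.} By Lemma \ref{lem: select}, for almost every $\Lambda$ there is a subsequence of contact points, with slopes in $Q_j$, to which Lemma \ref{lem: blow} applies. If $r$ was chosen small enough, then $\sigma^{n+1}>1-\theta$. By (\ref{e: F}) and (\ref{e: curved}), we have $F_0(x)\geq\ell^{-2}|x|^2-\rho_0^2$ for $|x|\leq r_2/\delta_j$. Together with (\ref{e: F}) and Lemma \ref{lem: blow}(2), this gives (I1) and (I2) for $\Psi_jP^j_t$, for any fixed $R$ and large $j$, with $C$ independent of $R$.

Apply (I1) with a larger radius. It shows that there is $R'$, independent of $j$, such that the polytopes contain the unit ball about $X+(0,R')$ for all $X\in B_R$. Hence every normal at a vertex in $B_R$ is a multiple of some $(q,-1)$ with $|q|\leq R'$. By Lemma \ref{lem: blow}(3), the rate at such a vertex equals $(1-\theta)(\sigma^{-(n+1)}+o(1))^\gamma\mu^\gamma$. This gives (I3).
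\end{proof}

\begin{lemma}[Comparison on one lattice]\label{lem: compare}
If a lattice $\Lambda$ carries an inner model of speed $a$ and an outer model of speed $b$, then $a\leq b$.
\end{lemma}
\begin{proof}
Suppose that $a>b$. We may use the same constant $C$ for both models. Let $N$ be the number of points of $\Lambda$ in the compact set
$$E_0:=\{C^{-1}|x|^2-C\leq y\leq|x|\},$$
and let $\omega_n$ be the volume of the unit ball of $\R^n$. We choose the following constants in turn.

First, fix $S>N(N/\omega_n)^\gamma$. Since $a>b$ and $\lambda>1$, there is $\tau_0<0$ with
$$\Pi'_{\tau_0-S}\subset\inte\Pi_{\tau_0}.$$
Since $\lambda>1$, there is $H>\max_{E_0}y$ with
\begin{equation}\label{e: lateral}
\Pi'_{\tau-S}\cap\{y=H\}\subset\Pi_\tau\qquad\text{for all }\tau\in[\tau_0,0].
\end{equation}
The set $E_1:=\Pi'_{\tau_0-S}\cap\{y\leq H\}$ is compact. Choose $h>0$ so that $\Pi_0$ contains the unit ball about $X+(0,h)$ for every $X\in E_1$. Finally, take $R>\max\{1,h,S-\tau_0\}$ so large that $E_0$, $E_1$ and all these balls lie in $\inte B_R$.

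Let $w_\tau$ and $w'_\tau$ be the inner and the outer process for this $R$. For $\tau_0-S\leq\tau<0$, the convex set $P'_\tau\cap\{y\leq H\}$ contains $(0,0)$ and, by (O1), misses $\partial B_R$. So it is contained in $\Pi'_\tau\cap E_1$.

We claim that, for all $\tau\in[\tau_0,0]$,
\begin{equation}\label{e: order}
w'_{\tau-S}\leq w_\tau\qquad\text{on }\Lambda\cap\{y<H\}.
\end{equation}
Whenever (\ref{e: order}) holds, we also have
\begin{equation}\label{e: inclusion}
P'_{\tau-S}\cap\{y\leq H\}\subset P_\tau.
\end{equation}
Indeed, a vertex of the left-hand side either is a vertex of $P'_{\tau-S}$ with $y<H$, or lies in $\{y=H\}$, where (\ref{e: lateral}) and (I1) apply.

At time $\tau_0$, (\ref{e: order}) holds because $E_1\subset\inte P_{\tau_0}$, so that $w_{\tau_0}=1$ on $\Lambda\cap E_1$. Divide $[\tau_0,0)$ into finitely many half-open intervals on which both $P=P_\tau$ and $P'=P'_{\tau-S}$ are constant. Assume that (\ref{e: order}) holds at the start of one of them. Let $X$ be a lattice point with $y<H$ and positive $w'$-mass. If $X$ is not a vertex of $P$, its $w$-mass stays constant. If $X$ is a vertex of $P$, then by (\ref{e: inclusion}) it is a vertex of $P'$, and $N_P(X)\subset N_{P'}(X)$. All normals $(q,-1)\in N_P(X)$ satisfy $|q|\leq h$, so
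$$\mu_P(X)\leq\mu^R_{P'}(X).$$
By (I3) and (O3), the $w'$-mass of $X$ decreases at least as fast as its $w$-mass. Hence (\ref{e: order}) holds on the closure of the interval, and the claim follows by induction.

Take $\tau=0$ in (\ref{e: inclusion}) and use (I2). Since the polytopes decrease,
$$P'_\tau\cap\{y\leq H\}\subset\{y\geq C^{-1}|x|^2-C\}\qquad\text{for }-S\leq\tau<0.$$
For such $\tau$ and for $|q|\leq1$, let $X$ be a vertex of $P'_\tau$ minimizing $y-q\cdot x$. By (O2), the segment from $(0,0)$ to $X$ lies in $P'_\tau\cap\{y\leq|x|\}$. Its part with $y\leq H$ lies in $E_0$, so it never reaches the height $H$. Thus $X\in E_0$.

It follows that, at each time in $[-S,0)$, some vertex in $E_0$ has $\mu^R\geq\omega_n/N$. By (O3), the total $w'$-mass in $E_0$ drops by at least $S(\omega_n/N)^\gamma>N$ during this interval. This is impossible, since that mass is at most $N$.
\end{proof}

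\begin{proof}[Proof of Theorem \ref{thm: speeds}]
Lemma \ref{lem: inner} gives $c\leq C_n$. If an outer speed $b_0$ satisfied $\max\{b_0,0\}<c$, we could choose an inner speed $a_0$ and numbers $\max\{b_0,0\}<b<a<a_0$. By Lemmas \ref{lem: outer} and \ref{lem: inner}, almost every lattice would carry both an inner model of speed $a$ and an outer model of speed $b$. This contradicts Lemma \ref{lem: compare}.
\end{proof}

\section{Convergence of the erosion to the $p$-flow}
Let $c$ be the constant of Theorem \ref{thm: speeds}. We have not yet shown that it is positive.

\begin{lemma}[Containment principle]\label{lem: contain}
Let $\{K_t\}_{[0,T)}$ be as in the Main Theorem. Let $\{C_t\}_{[0,t_*]}$ be a continuous family of convex bodies with the origin in their interiors and $C_0=K_0$. Suppose that, on $[0,t_*)$, it is a locally uniform limit of erosions on translates of $\e_jL$, with $\e_j\to0$. Then, for $t\in[0,t_*]$,
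\begin{enumerate}
\item $K_{at}\subset C_t$ if $a>c$ and $at<T$;
\item $C_t\subset K_{bt}$ if $0<b<c$ and $bt<T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\{M_t\}$ be a smooth family of positively curved bodies with the origin in their interiors. Define its relative speed by
$$v:=-\frac{\partial_ts}{s}\left(\frac{\cu}{s^{n+2}}\right)^{-\beta}.$$
This quantity is invariant under (\ref{e: symmetry}). Suppose that $M_t\subset C_t$ for $t$ near $t_0\in(0,t_*)$, and that the boundaries meet at a point $X_0$ at time $t_0$. We claim that $v\leq c$ there.

Let $0<\lambda<1$. By (\ref{e: symmetry}) and a shift of time, we may assume that $t_0=0$, that $X_0$ is the south pole with a horizontal tangent plane, and that all principal curvatures of $M_0$ at $X_0$ equal $\lambda$. Near this point, $\partial M_t$ is the graph of
$$\tfrac12\lambda|x|^2+v\lambda^{n\beta}t+O(|x|^3+|x||t|+t^2).$$
So (\ref{e: inner}) holds with $a_0=v\lambda^{n\beta}$ and any $\lambda_0\in(\lambda,1)$. Letting $\lambda\to1$ proves the claim. If instead $M_t\supset C_t$, the same argument with $\lambda>1$ shows that $v\lambda^{n\beta}$ is an outer speed. Theorem \ref{thm: speeds} then gives $\max\{v,0\}\geq c$.

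To prove (1), put $k=2(n+1)\beta$ and
$$g(t):=\max_{\Sp}\log\frac{s_{K_{at}}}{s_{C_t}}.$$
This function is continuous and $g(0)=0$. If it takes a positive value, there is $t'$ such that $g(t')>0$ and $ae^{-kg}>c$ on $[0,t']$. For small $\eta>0$, the function $g(t)-\eta/(t'-t)$ attains a positive maximum over $[0,t')$ at some $t_0>0$. Let
$$G(t):=g(t_0)+\frac\eta{t'-t}-\frac\eta{t'-t_0}.$$
Then $G\geq g$, with equality at $t_0$. So the bodies $M_t=e^{-G(t)}K_{at}$ lie in $C_t$ and touch its boundary at time $t_0$. Since $G'>0$, their relative speed at that time is at least $ae^{-kg(t_0)}>c$. This is a contradiction.

For (2), use $g(t)=\max\log(s_{C_t}/s_{K_{bt}})$. If $g$ takes a positive value, choose $t'$ with $g(t')>0$ and $be^{kg}<c$ on $[0,t']$, and define $t_0$ and $G$ as above. The bodies $M_t=e^{G(t)}K_{bt}$ contain $C_t$ and touch it at time $t_0$, with relative speed at most $be^{kg(t_0)}<c$. As $c>0$ in this case, this is again a contradiction.
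\end{proof}

\noindent\textbf{Proof of the main theorem}: Let $t_1>0$ satisfy $ct_1<T$, and choose $\varrho>0$ with $B_{2\varrho}\subset K_{ct_1}$. Take any sequence $\e_j\to0$ and any translates of $\e_jL$. Let $t_j$ be the smaller of $t_1$ and the first time at which $B_\varrho\not\subset P^{\e_j}_t$. By Lemma \ref{lem: upper} and the Arzel\`a--Ascoli argument, along a subsequence we have $t_j\to t_*$ and
$$P^{\e_j}_{\min\{t,t_j\}}\longrightarrow C_t\qquad\text{uniformly on }[0,t_1].$$
The family $\{C_t\}$ is continuous, $C_0=K_0$ and $C_t\supset B_\varrho$.

Letting $a\downarrow c$ in Lemma \ref{lem: contain}(1), we obtain $K_{ct}\subset C_t$ on $[0,t_*]$. In particular, $C_{t_*}\supset B_{2\varrho}$. Hence the erosion still contains $B_\varrho$ at the time it is cut off, for all large $j$. That time must therefore be $t_1$, and $t_*=t_1$.

If $c=0$, this shows that $C_t=K_0$ on $[0,t_1]$. When $K_0$ is the unit ball, this contradicts Lemma \ref{lem: lower}. So $c>0$. Letting $b\uparrow c$ in Lemma \ref{lem: contain}(2), we conclude that $C_t=K_{ct}$ on $[0,t_1]$. The limit does not depend on the sequence, and the theorem follows.\qed

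\medskip
\noindent\textbf{Proof of the corollary}: For $p=1$, both the flow and the erosion commute with translations. Place the origin at the point to which $K_t$ shrinks. By \cite{BA}, the Main Theorem applies. One peeling step takes the time $\delta^2=\e^{2(n+1)/(n+2)}$, so we obtain (1) and the lower bound in (2).

Given $\varrho\in(0,1)$, choose $t<T/c$ with $K_{ct}\subset\inte B_\varrho$. Then $P_t^\e\subset B_\varrho$ for small $\e$. The support function of a non-empty compact set has non-negative integral over $\Sp$. By Lemma \ref{lem: lower}, all points are therefore deleted within a further time $C(\varrho+\delta^2)$. Letting $\e\to0$ and then $\varrho\to0$ gives the upper bound in (2). For the last assertion, take $K=[0,1]^d$, $L=\mathbb Z^d$ and $\e=1/(N-1)$.\qed

\medskip
Finally, we identify the constant in the plane. Let $c_g=(\pi^2/(2\zeta(3)))^{1/3}$. It is proved in \cite{RRS} that $\lfloor c_gtN^{4/3}\rfloor$ peeling steps on the grid $N^{-1}\mathbb Z^2$ move the parabola $y=\lambda x^2/2$ upward by $\lambda^{1/3}t+o(1)$ as $N\to\infty$.

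A point survives a peeling step exactly when it lies in the convex hull of finitely many other remaining points. So, for fixed $N$, each layer of the region above the parabola is the increasing union of the corresponding layers of its bounded truncations. Truncating high enough, depending on $N$, and translating in space and time, we see that $\lambda x^2/2+\lambda^{1/3}t/c_g$ is a limit graph. Thus $\lambda^{1/3}/c_g$ is an inner speed for $\lambda<1$ and an outer speed for $\lambda>1$. By Theorem \ref{thm: speeds},
$$c(1,1)=\frac1{c_g}=\left(\frac{2\zeta(3)}{\pi^2}\right)^{1/3}.$$

\end{document}
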